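\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\p}{\mathfrak p}
\newcommand{\kk}{\mathfrak k}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathbf Q}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\bary}{bar}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
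\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[The threshold for the Labourie conjecture]{The threshold for the Labourie conjecture in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every split real semisimple group, we prove Labourie's uniqueness conjecture for all Hitchin minimal surfaces whose holomorphic differentials are pointwise smaller than a constant independent of the surface. In rank at least $3$, we show that for Gaussian differentials of fixed variance on a thick surface of genus $g$, the conjecture holds only with probability exponentially small in $g$. The transition between the two regimes occurs at variance of order $1/\log g$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Minimal surfaces for Hitchin representations}
Let $\Sigma_g$ be a closed oriented surface of genus $g\geq 2$, with Teichm\"uller space $\mathbf T_g$. Let $G$ be a split real semisimple Lie group of adjoint type and rank $r$, and let $N$ be its symmetric space, with any invariant metric. A \emph{minimal map} for a representation $\rho:\pi_1(\Sigma_g)\to G$ is a $\rho$-equivariant, weakly conformal, harmonic map $\tilde S\to N$, where $S\in\mathbf T_g$. By Hitchin \cite{Hi}, the minimal maps for representations in the Hitchin component are parametrized by the pairs $(S,q)$ with
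$$q=(q_2,\dots,q_r)\in\Q(S)=\bigoplus_{j=2}^rH^0(S,\K^{d_j}).$$
Here $\K$ is the canonical bundle and $2=d_1,d_2,\dots,d_r$ are the degrees of the basic invariant polynomials. We write $\rho_q$ for the representation and $f_q$ for the map. The Fuchsian locus is $q=0$.

Labourie proved that every Hitchin representation has a minimal map of least area, and conjectured that it has no other minimal map \cite{L1}. This is true in rank $2$ \cite{Sc,L2}. Markovi\'c found a counterexample for $\mathrm{PSL}(2,\R)^3$ in large genus \cite{M}. Markovi\'c, Sagman and Smillie then obtained counterexamples for this group in every genus, starting from unstable minimal surfaces in $\R^n$ \cite{MSS}. Sagman and Smillie extended that method to every $G$ of rank at least $3$, for $g\geq3$ \cite{SS}.

These counterexamples lie far out along specially chosen rays. In the other direction, the positive results we know in rank at least $3$ are local or infinitesimal, such as the rigidity of cyclic surfaces \cite{L2,LZ}. This leaves open how large the set
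$$\mathbf U(S)=\{q\in\Q(S): f_q\textrm{ is the only minimal map for }\rho_q\}$$
is, and whether uniqueness or its failure is the typical behaviour. The purpose of this paper is to answer these questions in large genus.

We measure differentials using the hyperbolic metric of $S$. Set $\|q\|_\infty=\max_j\sup_S|q_j|$ and $\|q\|^2=\sum_j\int_S|q_j|^2dA$. For $\sigma>0$, let $\PP_\sigma$ be the Gaussian probability measure on $\Q(S)$ with density proportional to $\exp(-\|q\|^2/\sigma^2)$. The mean of $|q_j|^2$ over $S$ is then of order $\sigma^2$.

\begin{thma}
Let $r\geq3$ and $\ell>0$. There are constants $0<\tau_0<\tau_1$, $c>0$ and $g_0$ such that the following holds for every $S$ of genus $g\geq g_0$ and systole at least $\ell$.
\begin{enumerate}
\item If $\sigma^2\leq\tau_0/\log g$, then $\PP_\sigma(\mathbf U(S))\geq1-1/g$.
\item If $\tau_1/\log g\leq\sigma^2\leq1$, then $\PP_\sigma(\mathbf U(S))\leq e^{-c\sqrt g}$.
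\item For each fixed $\sigma>0$ there are $c_\sigma,C_\sigma>0$, independent of $S$ and $g$, with
$$e^{-C_\sigma g}\leq\PP_\sigma(\mathbf U(S))\leq e^{-c_\sigma g}.$$
\end{enumerate}
\end{thma}

Mirzakhani proved that the Weil--Petersson probability of having systole less than $\ell$ is $O(\ell^2)$, uniformly in $g$ \cite{Mi}. Letting first $g\to\infty$ and then $\ell\to0$ gives the following.

\begin{cor}
Let $r\geq3$. Choose $S$ in moduli space according to the normalized Weil--Petersson volume, and then $q$ according to $\PP_{\sigma_g}$, with $\sigma_g\leq1$. As $g\to\infty$, the probability that $\rho_q$ has a unique minimal map tends to $1$ if $\sigma_g^2\log g\to0$, and to $0$ if $\sigma_g^2\log g\to\infty$.
\end{cor}

\begin{remark}
Our measures live on the space of minimal maps. We make no claim about the symplectic volume of the corresponding sets of representations. We also do not determine the best constants $\tau_0$ and $\tau_1$.
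\end{remark}

The two sides of Theorem A come from Theorems B and C below, whose proofs are independent of one another.

\subsection{Minimal surfaces near the Fuchsian locus}
The positive side is deterministic, and requires no assumption on the rank, the genus or the systole.

\begin{thmb}
There is $\varepsilon>0$ such that for every $g\geq2$, every $S\in\mathbf T_g$ and every $q\in\Q(S)$ with $\|q\|_\infty\leq\varepsilon$, the map $f_q$ is an embedding and is the only minimal map for $\rho_q$. Moreover, every closed branched minimal surface in $N/\rho_q$, of any genus and in any homotopy class, is contained in the image of $f_q$.
\end{thmb}

This is a higher rank counterpart of Uhlenbeck's uniqueness theorem for almost Fuchsian $3$-manifolds \cite{U}. Her argument uses the distance to the surface. In higher rank this function is of no use far from the surface: along a flat, arbitrarily small bending eventually creates focal points. One cannot fall back on a convex core either, since a Zariski dense subgroup of a simple group of higher rank does not act cocompactly on a proper convex subset of $N$ \cite{KL,Qu}.

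Instead we build an invariant vector field on $N$, not required to be a gradient, whose divergence is positive on every $2$-plane based outside the surface. Near the surface it is the gradient of the squared distance, as in the work of Tsai and Wang on strong stability \cite{TW}. Far from the surface it points away from a barycenter, in the style of Besson, Courtois and Gallot \cite{BCG}. Nearly totally geodesic surfaces in higher rank were studied by Davalo \cite{Da}, with applications to Anosov representations and domains of discontinuity.

\subsection{Unstable minimal surfaces in symmetric spaces}
The negative side has nothing to do with the Hitchin component. Let $N$ be any symmetric space of non-compact type. An equivariant minimal map $\tilde S\to N$ still determines differentials $q\in\Q(S)$ (see Section \ref{harm}). Its \emph{index} is the largest dimension of a space of equivariant variations, supported away from the branch points, on which the second variation of area is negative definite. For $R>0$, write $R\cdot q=(R^{d_j}q_j)_j$.

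\begin{thmc}
Let $N$ have rank at least $3$, and let $\ell,\sigma_1>0$. There are $A,g_0>0$, depending on $N$ and $\ell$, and $c>0$, depending also on $\sigma_1$, with the following property. Let $S$ have genus $g\geq g_0$ and systole at least $\ell$, let $0<\sigma\leq\sigma_1$, and put $\beta=e^{-A/\sigma^2}$. Then for all $q$ outside a set of $\PP_\sigma$-measure at most $\exp(-c\beta^2g)$:
\begin{enumerate}
\item for all $R\geq1$, every equivariant minimal map with differentials $R\cdot q$ has index at least $c\beta g$;
\item every equivariant minimal map with differentials $q$ has area at least $c\beta g$ more than the infimum of area among equivariant maps for its representation.
\end{enumerate}
\end{thmc}

\begin{remark}
For Hitchin representations the index is at most $3g-3$ (see \cite[Section 1]{SS}). So for fixed $\sigma$, the typical index has the largest possible order of growth.
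\end{remark}

The proof uses the principle of \cite{MSS,SS} that instability in $\R^r$ persists at high energy. We need a version that looks only at the differentials on a single disc. The estimates behind it are of the kind proved by Simpson \cite{Si} and Mochizuki \cite{Mo}, and we give a short direct argument. The idea of transplanting an unstable disc into a surface of large genus goes back to \cite{M}. We show that a random $q$ contains many such discs.

\section{Preliminaries}
Throughout, $c$ and $C$ denote positive constants that may change from line to line. All constants may depend on $N$ and on the choice of invariant polynomials below.

\subsection{Symmetric spaces}\label{symm}
Write $N=G/K$ with $G$ connected, and $\mathfrak g=\kk\oplus\p$. The metric comes from an invariant form $B$ on $\mathfrak g$, positive on $\p$ and negative on $\kk$. We extend $B$ complex bilinearly, and use the Hermitian norms $B(Y,\bar Y)$ on $\p^\C$ and $-B(Y,\bar Y)$ on $\kk^\C$. Each tangent space is identified with $\p$ up to the action of $K$, so brackets of tangent vectors make sense. The curvature tensor is $(Y,Y',W)\mapsto-[[Y,Y'],W]$.

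For $\nu\in T_pN$, let $|\ad_\nu|$ be the non-negative square root of $\ad_\nu^2$ on $T_pN$. We use the following standard facts.
\begin{itemize}
\item In a parallel frame along a geodesic with velocity $\nu$, the Jacobi equation is $J''=\ad_\nu^2J$.
\item The gradient of a Busemann function $b$ takes values in a single $G$-orbit in $TN$, and $\Hess b=|\ad_{\nabla b}|$.
\item The map $\exp_p^{-1}$ is $1$-Lipschitz.
\end{itemize}
For a vector field $Z$ and a $2$-plane $P$ with orthonormal basis $v_1,v_2$, put $\dv_PZ=\sum_i\langle\nabla_{v_i}Z,v_i\rangle$.

Let $\aaa\subset\p$ be a maximal abelian subspace, of dimension $r$. Fix homogeneous generators $I=(I_1,\dots,I_r)$ of the $K$-invariant polynomials on $\p^\C$, of degrees $d_j\geq2$, with $I_1(Y)=B(Y,Y)$. An element $\lambda\in\aaa^\C$ is \emph{regular} if no restricted root vanishes on it. If $\lambda$ is regular, then the $B$-gradients $\nabla I_j(\lambda)$ form a basis of $\aaa^\C$, and every $\varphi\in\p^\C$ with $I(\varphi)=I(\lambda)$ is $K^\C$-conjugate to $\lambda$ \cite{KR}. If $[\varphi,\bar\varphi]=0$, then the real and imaginary parts of $\varphi$ commute, so $\varphi$ is $K$-conjugate to an element of $\aaa^\C$.

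\subsection{Harmonic maps}\label{harm}
Let $f$ be a harmonic map to $N$ and $z=x+iy$ a local coordinate. Then $\Phi=f_z$ is a holomorphic section of $f^*TN\otimes\C$, and the $q_j=I_j(\Phi)dz^{d_j}$ are holomorphic differentials. The map is minimal exactly when $q_1=0$. If $W$ is a holomorphic section with $[\Phi,W]=0$, the Bochner formula reads
\begin{equation}\label{bochner}
\partial_z\partial_{\bar z}|W|^2=|\nabla_zW|^2+|[\bar\Phi,W]|^2.
\end{equation}

The energy of a map $F$, for the complex structure with Beltrami coefficient $\mu$, is
$$\mathcal E(\mu,F)=2\int\frac{(1+|\mu|^2)|F_z|^2-2\re\big(\mu B(F_z,F_z)\big)}{1-|\mu|^2}\,dx\,dy.$$
It is at least the area of $F$, with equality when $F$ is conformal for $\mu$. Let $f$ be minimal, let $\mu$ and $V\in\Gamma(f^*TN)$ have compact support in a coordinate disc, and put $F_s=\exp_f(sV)$. In parallel frames,
$$(F_s)_z=\cosh(s|\ad_V|)\Phi+\frac{\sinh(s|\ad_V|)}{|\ad_V|}\nabla_zV.$$
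Therefore
\begin{equation}\label{expand}
\mathcal E(s\mu,F_s)-\mathcal E(0,f)=2s^2\,\mathbf L(\mu,V)+O(s^3),
\end{equation}
where
$$\mathbf L(\mu,V)=\int|\nabla_zV|^2+|[\Phi,V]|^2+2|\mu|^2|\Phi|^2-4\re\big(\mu B(\Phi,\nabla_zV)\big).$$
The error term depends only on bounds for $|\mu|$, $|V|$, $|\Phi|$ and $\|\nabla V\|_{L^2}$ on the supports. In particular, the second variation of area in the direction $V$ is at most $4\mathbf L(\mu,V)$.

\subsection{The Hitchin section}
Now let $G$ be split and adjoint. Take a principal $\mathfrak{sl}(2,\R)$ compatible with the Cartan decomposition. Its complexification is spanned by nilpotent elements $e,\bar e\in\p^\C$ and their bracket, and its centralizer is trivial. It determines a totally geodesic hyperbolic plane in $N$, whose $G$-translates we call \emph{principal planes}. We scale the metric on $N$ so that these have curvature $-1$.

Hitchin \cite{Hi} uses this subalgebra to induce a holomorphic $K^\C$-bundle from $\K$, and considers the Higgs fields $\Phi=\bar e+\sum_jq_j'e_j$. Here the $e_j$ form a homogeneous basis of the centralizer of $e$, and $q_j'\in H^0(S,\K^{d_j})$. The tuples $q'$ and $I(\Phi)$ differ by a weighted homogeneous polynomial automorphism. There is a unique reduction $h$ to $K$ satisfying
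\begin{equation}\label{hitchin}
F_h+[\Phi,\Phi^{*_h}]=0.
\end{equation}
The associated $\p$-bundle with its connection is $f^*TN$ for an equivariant harmonic map $f$, and $\Phi=\partial f$. When $I(\Phi)=(0,q)$, this map is $f_q$. For $q=0$, the solution $h_0$ comes from the hyperbolic metric, and $f_0$ is an isometry onto a principal plane.

Every Hitchin representation has a minimal map that minimizes area among all equivariant maps. This is due to Labourie \cite{L1}; see \cite[Section 1.1]{SS} for the references that cover general $G$.

\section{Minimal surfaces near the Fuchsian locus}
In this section $G$ is split and adjoint, and we identify $\tilde S$ with $\HH$.

\subsection{Nearly Fuchsian maps}
\begin{defn}
A conformal harmonic map $f:\HH\to N$ is \emph{$\epsilon$-Fuchsian} if $|\nabla df|\leq\epsilon$ and, at each point, $df$ is within $\epsilon$ of a linear isometry onto the tangent plane of a principal plane.
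\end{defn}

\begin{lem}\label{ift}
For each $\epsilon>0$ there is $\varepsilon>0$, independent of $S$, such that $f_q$ is $\epsilon$-Fuchsian whenever $\|q\|_\infty\leq\varepsilon$.
\end{lem}
\begin{proof}
Write $h=h_0\exp\xi$, where $\xi$ is a section of the bundle with fiber $i\kk$. We use H\"older norms computed on unit balls of $\HH$. Equation \eqref{hitchin} takes the form $\mathcal H(\xi,q')=0$, where $\mathcal H:C^{2,\alpha}\times C^{\alpha}\to C^\alpha$ is given by a smooth local expression that is the same for all $S$.

We have $\mathcal H(0,0)=0$. The derivative in $\xi$ at this point is a multiple of $L=\nabla^*\nabla+\mathcal P$, where $\langle\mathcal P\xi,\xi\rangle$ is a positive multiple of $|[e,\xi]|^2$. If $\xi\in i\kk$ commutes with $e$, then it commutes with $\bar e$, so $\xi=0$. Hence $\mathcal P\geq c$. Thus $L$ is invertible, and the maximum principle for $|\xi|^2$ gives $\sup|\xi|\leq C\sup|L\xi|$. Interior Schauder estimates on $\HH$ then bound $L^{-1}:C^\alpha\to C^{2,\alpha}$ independently of $S$.

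If $\|q\|_\infty$ is small, then so is $\|q'\|_\infty$, and hence so is $\|q'\|_{C^1}$, by Cauchy's estimates. The implicit function theorem gives a solution with $\|\xi\|_{C^{2,\alpha}}\leq C\|q'\|_\infty$, with constants independent of $S$. By uniqueness, this is the solution defining $f_q$. Since $\bar e$ is parallel for $h_0$, the lemma follows.
\end{proof}

From now on $f$ is an $\epsilon$-Fuchsian map with image $M$, and $\epsilon$ is small. The second fundamental form $\II$ of $M$ is traceless and satisfies $|\II|\leq C\epsilon$. No nonzero vector of $\p$ commutes with a principal plane. So by compactness there is $c_0>0$ such that, for every orthonormal basis $w_1,w_2$ of a tangent plane of $M$,
\begin{equation}\label{nocomm}
|[\nu,w_1]|^2+|[\nu,w_2]|^2\geq c_0|\nu|^2\qquad\textrm{for all }\nu.
\end{equation}

\begin{lem}\label{bilip}
Let $\delta>0$. If $\epsilon$ is small enough, then for all $x,y\in\HH$,
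$$(1-\delta)d(x,y)\leq d(f(x),f(y))\leq(1+\delta)d(x,y).$$
\end{lem}
\begin{proof}
The upper bound is clear. The unit vectors tangent to principal planes form one $G$-orbit $\mathcal O\subset TN$. Two commuting vectors of $\mathcal O$ at the same point lie in a common maximal abelian subspace and are conjugate under its Weyl group. So they are either equal or make an angle that is bounded below. After decreasing $\delta$, compactness gives $c(\delta)>0$ such that
\begin{equation}\label{cone}
\langle|\ad_\nu|w,w\rangle\geq c(\delta)\quad\textrm{if }\nu,w\in\mathcal O\textrm{ and }1-\delta\leq\langle\nu,w\rangle\leq1-\delta/4.
\end{equation}

Let $\gamma$ be the image under $f$ of the unit speed geodesic from $x$ to $y$. Then $|\gamma''|\leq\epsilon$, and $\gamma'$ stays within $\epsilon$ of $\mathcal O$. Choose a Busemann function $b$ with $\nabla b\in\mathcal O$ and $|\nabla b-\gamma'(0)|\leq\epsilon$ at $\gamma(0)$. Put $\psi=\langle\nabla b,\gamma'\rangle$, so that $\psi(0)\geq1-\epsilon$. At any time when $\psi=1-\delta/2$, \eqref{cone} gives
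$$\psi'=\langle|\ad_{\nabla b}|\gamma',\gamma'\rangle+\langle\nabla b,\gamma''\rangle\geq c(\delta)-C\epsilon>0.$$
Hence $\psi>1-\delta/2$ at all times. Since $b$ is $1$-Lipschitz, this proves the lower bound.
\end{proof}

In particular, $f$ is a proper embedding. Let $t(p)$ be the distance from $p\in N$ to $M$.

\subsection{The nearest point projection}
\begin{lem}\label{near}
There is $c_1>0$ with the following property. For every $T\geq1$, if $\epsilon$ is small enough in terms of $T$, then each $p$ with $t(p)<T$ has a unique nearest point $f(\pi(p))$ in $M$, the map $\pi$ is smooth, and the vector field
$$Z_0(p)=-\exp_p^{-1}f(\pi(p))=\nabla(t^2/2)$$
satisfies $\dv_PZ_0\geq c_1\min(t,1)^2$ for every $2$-plane $P$ in $\{t<T\}$.
\end{lem}
The important point is that $c_1$ does not depend on $T$.
\begin{proof}
Let $f(x_0)$ be a nearest point to $p$. By Lemma \ref{bilip}, any other one comes from the ball $B(x_0,4T)$, and $d(p,f(x))\leq9T$ on this ball. The Hessian of $x\mapsto d(p,f(x))^2/2$ there is at least $(1-\epsilon)^2-9T\epsilon>0$. So the minimum is unique and nondegenerate, and $\pi$ is smooth.

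Put $p_0=f(\pi(p))$ and $\nu=\exp_{p_0}^{-1}p$, and identify tangent spaces along $[p_0,p]$ by parallel transport. Let $v_1,v_2$ be an orthonormal basis of $P$, and let $w_i=d(f\circ\pi)(v_i)$. Let $J_i$ be the Jacobi field with $J_i(0)=w_i$ and $J_i(1)=v_i$. The second variation formula for the energy of a path gives
$$\dv_PZ_0=X-\sum_i\langle\II(w_i,w_i),\nu\rangle,\qquad X=\sum_i\int_0^1|J_i'|^2+|[\nu,J_i]|^2.$$

Let $\Delta^2=\sum_i\int_0^1|J_i'|^2\leq X$. Then $|J_i(s)-w_i|\leq\Delta$ for all $s$. Hence the Gram matrix of $w_1,w_2$ is within $C(\Delta+\Delta^2)$ of the identity, and so is the tensor $\sum_iw_i\otimes w_i$ on $T_{p_0}M$. If $\Delta$ is smaller than a certain constant, then \eqref{nocomm} gives $X\geq c_0t^2/2$. Otherwise $X\geq\Delta^2$ is bounded below. In both cases,
$$X\geq c\min(t,1)^2,$$
with $c$ independent of $T$.

It follows that $t\leq T\min(t,1)\leq CT\sqrt X$. Because $\II$ is traceless,
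$$\Big|\sum_i\langle\II(w_i,w_i),\nu\rangle\Big|\leq C\epsilon t(\Delta+\Delta^2)\leq C\epsilon TX.$$
For small $\epsilon$ this is at most $X/2$.
\end{proof}

\subsection{The barycenter projection}
Far from $M$ we replace $\pi$ by a map that is defined on all of $N$. The vector field below involves only first derivatives of this map, so the term $\langle\II,\nu\rangle$, which grows with $t$, never appears.

\begin{lem}\label{far}
There are $c_2,C_2>0$ such that, for $\epsilon$ small, there is a $C^1$ map $\bary:N\to\HH$ with the following properties.
\begin{enumerate}
\item If $f$ is equivariant, then so is $\bary$.
\item For all $p\in N$ and $x\in\HH$, we have $d\big(f(\bary(p)),f(x)\big)\leq C_2\big(1+d(p,f(x))\big)$.
\item The field $Z_1(p)=-\exp_p^{-1}f(\bary(p))$ satisfies $\dv_PZ_1\geq c_2$ for every $2$-plane $P$ in $\{t\geq1\}$.
\end{enumerate}
\end{lem}
\begin{proof}
We first fix constants. Let $\nu$ be a vector at a point of $M$ with $|\nu|\geq1$, and set
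$$\Pi_\nu=\frac{|\ad_\nu|}{\sinh|\ad_\nu|},\qquad 0<\Pi_\nu\leq1.$$
By \eqref{nocomm}, some unit vector $w$ tangent to $M$ has $\langle\ad_\nu^2w,w\rangle\geq c_0|\nu|^2/2$. Also $|\ad_\nu|\leq C|\nu|$. So a definite part of $w$ lies in eigenspaces of $|\ad_\nu|$ with eigenvalue at least $c|\nu|\geq c$. Hence there is a constant $c_3\in(0,3/4)$ with
\begin{equation}\label{contract}
|\Pi_\nu w|^2\leq1-c_3.
\end{equation}
Fix $a>3$ with $a\sqrt{4-c_3}<6$, then fix $\delta>0$ with $a(1-\delta)>3$, and take $\epsilon$ small enough for Lemma \ref{bilip}.

Define
$$F_p(x)=\int_{\HH}\frac{\cosh^2d(x,y)}{\cosh^ad(p,f(y))}\,dA(y).$$
Circles in $\HH$ have length $O(e^{\mathrm{radius}})$ and $a(1-\delta)>3$, so the integral converges locally uniformly. Put
$$u=\nabla_x\log\cosh d(x,y),\qquad \theta=d_p\log\cosh d(p,f(y)).$$
Both have norm at most $1$. Let $\EE$ denote the average over $y$ against the probability measure proportional to the integrand, and let $\mathcal M=\EE[u\otimes u]$. The Hessian of $\cosh d(\cdot,y)$ is $\cosh d(\cdot,y)$ times the metric. Therefore we may differentiate under the integral to get
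$$\nabla_xF=2F\,\EE[u],\qquad\Hess_xF=2F(1+\mathcal M),\qquad d_p\nabla_xF=-2aF\,\EE[u\otimes\theta].$$
So $F_p$ is strictly convex and proper. Let $\bary(p)$ be its minimum point. Property (1) is clear, and by the implicit function theorem $\bary$ is $C^1$, with
\begin{equation}\label{dbar}
d\bary(v)=a(1+\mathcal M)^{-1}\EE[\theta(v)u].
\end{equation}

In particular $\bary$ is $a$-Lipschitz. If $p=f(x)$, then $F_p(x)\leq C$ by Lemma \ref{bilip}. Integrating over the unit ball around $x$ shows that $F_p(x')\geq ce^{2d(x,x')}$ for all $x'$. Thus $d(\bary(f(x)),x)\leq C$, and (2) follows.

For (3), let $p_1=f(\bary(p))$ and $\nu=\exp_{p_1}^{-1}p$, so that $|\nu|\geq t(p)\geq1$. Identify tangent spaces along $[p_1,p]$ by parallel transport. Then $\nabla_vZ_1=J'(1)$, where $J$ is the Jacobi field with $J(0)=df(d\bary(v))$ and $J(1)=v$. That is,
$$\nabla_vZ_1=|\ad_\nu|\coth|\ad_\nu|\,v-\Lambda\,d\bary(v),\qquad\Lambda=\Pi_\nu\circ df.$$
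The first operator is at least the identity. Let $v_1,v_2$ be an orthonormal basis of $P$. By \eqref{dbar}, the bound $|\theta|\leq1$ and Cauchy--Schwarz,
\begin{align*}
\sum_i\langle v_i,\Lambda\,d\bary(v_i)\rangle&\leq a\,\EE\big|\Lambda(1+\mathcal M)^{-1}u\big|\\
&\leq a\Big(\tr\big(\Lambda^*\Lambda\,\mathcal M(1+\mathcal M)^{-2}\big)\Big)^{1/2}.
\end{align*}
By \eqref{contract}, the two eigenvalues of $\Lambda^*\Lambda$ are at most $(1+\epsilon)^2$ and $(1+\epsilon)^2(1-c_3)$. Let $m_1\geq m_2\geq0$ be the eigenvalues of $\mathcal M$, so that $m_1+m_2\leq1$. The function $\kappa(m)=m/(1+m)^2$ is increasing and concave on $[0,1]$. Hence the trace above is at most
$$(1+\epsilon)^2\big(\kappa(m_1)+(1-c_3)\kappa(m_2)\big),$$
and $\kappa(m_1)+\kappa(m_2)\leq2\kappa(1/2)=4/9$.

If $\kappa(m_2)\geq1/9$, then the expression in parentheses is at most $(4-c_3)/9$. Otherwise it is at most $1/4+1/9$, which is again at most $(4-c_3)/9$ because $c_3<3/4$. We conclude that
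$$\dv_PZ_1\geq2-\frac a3(1+\epsilon)\sqrt{4-c_3}.$$
By the choice of $a$, this is bounded below by a positive constant when $\epsilon$ is small.
\end{proof}

\subsection{Proof of Theorem B}
We join the two fields with a logarithmic cut-off. For $T$ large, let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[T/2,\infty)$, with $0\leq s\chi'(s)\leq2/\log(T/2)$. Put
$$Z=(1-\chi(t))Z_0+\chi(t)Z_1.$$
On $\{1\leq t<T\}$, Lemma \ref{far}(2) and the Lipschitz property of $\exp_p^{-1}$ give $|Z_1-Z_0|\leq2C_2t$. Hence, on $\{t\geq1\}$,
$$\dv_PZ\geq\min(c_1,c_2)-\frac{4C_2}{\log(T/2)}.$$
Fix $T$ so that this is positive. Then fix $\epsilon$ as in Lemmas \ref{near} and \ref{far}, and $\varepsilon$ as in Lemma \ref{ift}. For $f=f_q$ with $\|q\|_\infty\leq\varepsilon$, we obtain a $\rho_q$-invariant $C^1$ vector field with $\dv_PZ\geq0$ everywhere, and with strict inequality outside $M$.

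The first variation formula says that the integral of $\dv_PZ$ over a closed branched minimal surface in $N/\rho_q$ is zero, where $P$ is the tangent plane. So any such surface is contained in $M/\rho_q$.

Finally, let $f':\tilde S'\to N$ be a minimal map for $\rho_q$. It is not constant, since $\rho_q$ has no fixed point. By the above, $f'=f_q\circ v$ for an equivariant, weakly conformal map $v$ with isolated branch points. The induced map $S'\to S$ is homotopic to the identity, so it is holomorphic of degree one. Thus $S'=S$ in $\mathbf T_g$, and $f'=f_q$. \qed

\section{Unstable minimal discs}
In this section and the next, $N$ is a symmetric space of non-compact type and rank $r\geq3$. Let $\D$ be the unit disc, with coordinate $w$.

\subsection{The model in $\R^r$}
Choose orthonormal vectors $H_1,H_2,H_3\in\aaa$ whose span contains a regular vector, and complete them to an orthonormal basis $(H_k)$ of $\aaa$. Put
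$$\lambda(w)=(1-4w^2)H_1+i(1+4w^2)H_2+4wH_3.$$
Then $B(\lambda,\lambda)=0$ and $\lambda$ has no zeros. The three coefficients are linearly independent, so $\lambda$ is regular outside a finite set $E$. Define polynomials $\phi_j=I_j(\lambda)$, and note that $\phi_1=0$.

\begin{lem}\label{model}
There are smooth $\mu:\D\to\C$ and $v:\D\to\aaa$, with compact support in $\D-E$, such that
$$\mathbf L_0:=\int|v_w|^2+2|\mu|^2|\lambda|^2-4\re\big(\mu B(\lambda,v_w)\big)<0.$$
\end{lem}
\begin{proof}
The choice $\mu=\overline{B(\lambda,v_w)}/|\lambda|^2$ turns the integral into
\begin{equation}\label{flat}
\int|v_w|^2-2\frac{|B(\lambda,v_w)|^2}{|\lambda|^2}.
\end{equation}
The area density of a map $F$ is $2\sqrt{|F_w|^4-|B(F_w,F_w)|^2}$. Expanding it shows that \eqref{flat} is a quarter of the second variation of area of $2\re\int\lambda\,dw$ in the direction $v$. This map parametrizes a piece of Enneper's surface whose Gauss image contains a closed hemisphere in its interior. By the classical criterion of Schwarz it is unstable, so \eqref{flat} is negative for some compactly supported $v$.

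The form \eqref{flat} is continuous for the Dirichlet norm, and finite sets have zero capacity. So a logarithmic cut-off, as in \cite[Section 4.4]{MSS}, moves the support of $v$ off $E$.
\end{proof}

Fix $\mu$ and $v$, and an open set $\Omega\Subset\D-E$ containing their supports.

\subsection{High energy}
\begin{prop}\label{local}
There are $\epsilon_0,R_0,c,C>0$ with the following property. Let $R\geq R_0$, and let $f:\D\to N$ be a conformal harmonic map with
\begin{equation}\label{good}
\big|R^{-d_j}I_j(f_w)-\phi_j\big|\leq\epsilon_0\quad\textrm{on }\D,\qquad j=2,\dots,r.
\end{equation}
Then $f$ is an immersion on $\Omega$, and there is $V$ supported in $\Omega$ with $\mathbf L(\mu,V)\leq-cR^2$. Moreover, $|f_w|$, $|V|$ and $\|\nabla V\|_{L^2}$ are at most $CR$ on $\Omega$.
\end{prop}
\begin{proof}
Consider any sequence of such maps with $R\to\infty$ and with the left side of \eqref{good} tending uniformly to $0$. It is enough to construct $V$ with uniform bounds and with $R^{-2}\mathbf L(\mu,V)\to\mathbf L_0$. We suppress the index of the sequence, and write $\Phi=f_w=R\varphi$.

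\emph{Step 1: $\varphi$ is locally bounded.} An element of $\p^\C$ that commutes with its conjugate and has $I=0$ is zero. By compactness of the unit sphere, $|[\bar\Phi,\Phi]|^2\geq c|\Phi|^4$ whenever $|\Phi|\geq C\max_j|I_j(\Phi)|^{1/d_j}$. Together with \eqref{bochner}, this shows that
$$\partial_w\partial_{\bar w}\log|\Phi|^2\geq c|\Phi|^2\qquad\textrm{wherever }|\Phi|\geq CR.$$
For $\varrho<1$, the function $U=2c^{-1}\varrho^2(\varrho^2-|w|^2)^{-2}$ satisfies $\partial_w\partial_{\bar w}\log U=cU$ on $\{|w|<\varrho\}$. Choose $k\geq1$ of order $R^2$ with $kU\geq C^2R^2$. The ratio $|\Phi|^2/(kU)$ tends to zero at the boundary, and by the maximum principle it cannot have a maximum greater than $1$. So $|\varphi|$ is bounded on compact sets.

\emph{Step 2: a holomorphic frame.} Fix an open set $\Omega'$ with $\Omega\Subset\Omega'\Subset\D-E$. The restriction of $I$ to $\aaa^\C$ is a local biholomorphism at regular points. So, far along the sequence, there are holomorphic maps $\hat\lambda:\Omega'\to\aaa^\C$ with $I(\hat\lambda)=I(\varphi)$, converging uniformly to $\lambda$. In particular $\varphi\neq0$ on $\Omega'$. Write $H_k=\sum_jc_{kj}\nabla I_j(\hat\lambda)$, with holomorphic coefficients $c_{kj}$, and put
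$$W_k=\sum_jc_{kj}\nabla I_j(\varphi).$$
These are holomorphic sections of $f^*TN\otimes\C$, and they are bounded by Step 1. An element of $K^\C$ taking $\hat\lambda$ to $\varphi$ takes $H_k$ to $W_k$. Therefore
$$[\varphi,W_k]=0,\qquad B(W_k,W_l)=\delta_{kl},\qquad\varphi=\sum_k\hat\lambda^kW_k.$$
In particular $|W_k|^2=1+2|\im W_k|^2$. If $[\varphi,\bar\varphi]=0$ at a point, then the conjugating element can be taken in $K$, and $W_k$ is real at that point. Now $W_k$ is a continuous function of the pair $(\varphi,\hat\lambda)$, which ranges over a compact set. So for each $\delta>0$ there is $C_\delta$ with
\begin{equation}\label{real}
|\im W_k|\leq\delta+C_\delta|[\varphi,\bar\varphi]|.
\end{equation}

\emph{Step 3: the frame becomes real and parallel.} For a test function $\eta\geq0$ on $\Omega'$, \eqref{bochner} gives
\begin{equation}\label{tested}
\int\eta\Big(|\nabla_wW_k|^2+R^2|[\bar\varphi,W_k]|^2\Big)=2\int\eta_{w\bar w}|\im W_k|^2.
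\end{equation}
The right side is bounded. Hence $[\bar\varphi,W_k]\to0$ in $L^2_{\mathrm{loc}}$, and so $[\bar\varphi,\varphi]\to0$ in $L^2_{\mathrm{loc}}$. By \eqref{real}, $\im W_k\to0$ in $L^2_{\mathrm{loc}}$. Returning to \eqref{tested}, we find that
$$\nabla_wW_k\to0\quad\textrm{and}\quad R\,[\bar\varphi,W_k]\to0\qquad\textrm{in }L^2(\Omega).$$

\emph{Step 4: the variation.} Write $v=\sum v^kH_k$, and put $V=R\sum_kv^k\re W_k$. Since $W_k$ is holomorphic and commutes with $\varphi$,
$$R^{-1}\nabla_wV=\sum_kv^k_w\re W_k+\tfrac12v^k\nabla_wW_k,\qquad R^{-1}[\Phi,V]=\tfrac R2\sum_kv^k[\varphi,\bar W_k].$$
The bounds on $V$ follow from Steps 1--3. By Step 3, $R^{-1}[\Phi,V]\to0$ in $L^2$. Also, in $L^1(\Omega)$,
$$R^{-2}|\nabla_wV|^2\to|v_w|^2,\qquad|\varphi|^2\to|\lambda|^2,\qquad R^{-2}B(\Phi,\nabla_wV)\to B(\lambda,v_w).$$
Thus $R^{-2}\mathbf L(\mu,V)\to\mathbf L_0$.
\end{proof}

\section{Random differentials}
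Fix $\ell$, which we may assume is at most $1$, and let $S$ have systole at least $\ell$. Constants may now depend on $\ell$. For $x\in S$, let $\|q\|_x$ be the $L^2$ norm of $q$ on the embedded disc $B(x,\ell/4)$. By the mean value inequality,
\begin{equation}\label{mean}
\max_j\sup_{B(x,\ell/8)}|q_j|\leq C\|q\|_x.
\end{equation}

\subsection{Planting the model}
\begin{lem}\label{plant}
There are $A,\eta,g_0>0$ such that the following holds if $g\geq g_0$. For every $x\in S$ there are $q^x\in\Q(S)$ with $\|q^x\|^2\leq A$, and a coordinate disc $\{|w|<1\}\subset B(x,\ell/8)$, such that
$$\|q-q^x\|_x\leq\eta\quad\Longrightarrow\quad\big|R_0^{-d_j}q_j/dw^{d_j}-\phi_j\big|\leq\epsilon_0\ \textrm{ on }\{|w|<1\}\textrm{ for all }j.$$
\end{lem}
\begin{proof}
Let $n$ be the largest degree of the $\phi_j$, and let $z$ be a Poincar\'e disc coordinate centered at $x$. We claim that for $0\leq k\leq n$ and each $d=d_j$ there is $s_k\in H^0(S,\K^d)$ with
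$$\|s_k\|\leq C,\qquad s_k=(z^k+O(z^{n+1}))\,dz^d.$$

For $g$ large, there is a ball $\mathcal B$ around $x$, of bounded radius at least $\ell$, with area at least $4\pi(n+1)$. Indeed, a ball of large radius is either all of $S$ or contains many disjoint discs of radius $\ell/4$. Solve
$$i\partial\bar\partial\psi=2\pi(n+1)\Big(\delta_x-\frac{1_{\mathcal B}\,dA}{\mathrm{Area}(\mathcal B)}\Big).$$
Let $\chi$ be a fixed cut-off function, supported in $B(x,\ell/4)$ and equal to $1$ on $B(x,\ell/8)$. Write $\psi=(n+1)\chi\log|z|^2+\psi_1$. Then $\Delta\psi_1$ is bounded, has integral zero, and is supported in the closure of $\mathcal B$.

A fixed neighbourhood of $\mathcal B$ is covered by a bounded number of embedded discs, linked by overlaps of definite area. The Poincar\'e inequality on their union therefore has a uniform constant, and integration by parts gives $\|\nabla\psi_1\|_{L^2(S)}\leq C$. Interior estimates then bound the oscillation of $\psi_1$ on $\mathcal B$, and the maximum principle bounds it on $S$. So we may assume that $|\psi_1|\leq C$.

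With the weight $e^{-\psi}$, the bundle $\K^{d-1}$ has curvature at least $(d-1-\frac12)dA\geq\frac12dA$. H\"ormander's theorem \cite[Chapter VIII]{De} gives a section $u$ of $\K^d$ with
$$\bar\partial u=\bar\partial(\chi z^kdz^d),\qquad\int|u|^2e^{-\psi}dA\leq C.$$
Since $\psi\leq C$, we have $\|u\|\leq C$. Near $x$, the section $u$ is holomorphic, and the singularity of the weight forces it to vanish to order $n+1$. So $s_k=\chi z^kdz^d-u$ proves the claim. By Cauchy's estimates, the $O(z^{n+1})$ term is uniform.

Now let $z=\delta w$. If $\phi_j=\sum_ka_{jk}w^k$, put $q^x_j=R_0^{d_j}\sum_ka_{jk}\delta^{-k-d_j}s_k$. Then $R_0^{-d_j}q_j^x/dw^{d_j}=\phi_j+O(\delta)$ on $\{|w|<1\}$. Fix $\delta$ so small that this error is at most $\epsilon_0/2$ and the disc lies in $B(x,\ell/8)$. This determines $A$, and \eqref{mean} provides $\eta$.
\end{proof}

\subsection{Gaussian estimates}
We use two general theorems. The first is Gaussian concentration \cite{Le}: if $\Psi$ is $L$-Lipschitz on $\Q(S)$, then each of the events $\Psi\geq\EE\Psi+s$ and $\Psi\leq\EE\Psi-s$ has $\PP_\sigma$-probability at most $\exp(-s^2/(L\sigma)^2)$. The second is the Gaussian correlation inequality \cite{Ro}: the probability of an intersection of symmetric closed convex sets is at least the product of their probabilities.

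\begin{lem}\label{ball}
For every $x\in S$ we have $\EE\|q\|_x^2\leq C\sigma^2$. For all $s,\sigma_1>0$ there is $c(s,\sigma_1)>0$ such that, for $\sigma\leq\sigma_1$ and any $q^0\in\Q(S)$,
$$\PP_\sigma\big(\|q-q^0\|_x\leq s\big)\geq c(s,\sigma_1)\,e^{-\|q^0\|^2/\sigma^2}.$$
\end{lem}
\begin{proof}
Diagonalizing, we can write $\|q\|_x^2=\sigma^2\sum_k\alpha_k|\xi_k|^2$, where the $\xi_k$ are independent standard complex Gaussians and the $\alpha_k$ are decreasing. Restriction to $B(x,\ell/4)$ factors through a norm non-increasing map to the space of $L^2$ holomorphic tuples on $B(x,\ell/2)$. By the min-max principle, $\alpha_k\leq\alpha_k^0$, where the $\alpha^0_k$ are the corresponding eigenvalues for restriction from $B(x,\ell/2)$ to $B(x,\ell/4)$. These do not depend on $S$, and they decay geometrically, since the eigenvectors are monomials.

This gives the first claim. It also gives the second for $q^0=0$, because $\sum\alpha_k^0|\xi_k|^2$ is smaller than any given positive number with positive probability. Finally, for a symmetric set $Y$, averaging the density over $\pm q$ gives
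$$\PP_\sigma(q^0+Y)=e^{-\|q^0\|^2/\sigma^2}\int_Y\cosh\big(2\re\langle q,q^0\rangle/\sigma^2\big)\,d\PP_\sigma\geq e^{-\|q^0\|^2/\sigma^2}\PP_\sigma(Y).\qedhere$$
\end{proof}

\subsection{Proof of Theorem C}
Take a maximal family of disjoint discs $B(x_i,\ell/4)$, $i=1,\dots,m$. Comparing areas gives $m\geq cg$. With the notation of Lemma \ref{plant}, call $i$ \emph{good} for $q$ if $\|q-q^{x_i}\|_{x_i}\leq\eta$. The number of good indices is at least
$$\Psi(q)=\sum_{i=1}^m\min\Big(1,\big(2-2\eta^{-1}\|q-q^{x_i}\|_{x_i}\big)_+\Big).$$
By Lemma \ref{ball} with $s=\eta/2$, we have $\EE\Psi\geq c\beta m$. Since the discs are disjoint, $\sum_i\|q\|_{x_i}\leq\sqrt m\,\|q\|$, so $\Psi$ is $(2\sqrt m/\eta)$-Lipschitz. By concentration,
$$\PP_\sigma\big(\Psi\leq c\beta m/2\big)\leq\exp\Big(-\frac{c^2\eta^2\beta^2m}{16\sigma_1^2}\Big).$$
So, after decreasing $c$, there are at least $c\beta g$ good indices outside a set of measure $\exp(-c\beta^2g)$.

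Suppose $q$ is outside this set, and let $f$ be an equivariant minimal map with differentials $R\cdot q$, where $R\geq1$. On the coordinate disc of each good index, $f$ satisfies \eqref{good} with $RR_0$ in place of $R$. Proposition \ref{local} gives pairs $(\mu_i,V_i)$ with disjoint supports and $\mathbf L(\mu_i,V_i)<0$. For real $a_i$, the second variation of area in the direction $\sum a_iV_i$ is at most $4\sum a_i^2\mathbf L(\mu_i,V_i)$. This proves (1).

When $R=1$, the bounds in Proposition \ref{local} make the error in \eqref{expand} uniform. So there is a fixed $s>0$ for which the deformation $(s\mu_i,\exp_f(sV_i))$ lowers the energy on each good disc by a definite amount. Carry out all of these deformations at once, equivariantly. The area of the new map is at most its energy for the new complex structure, while the area of $f$ equals its energy. This proves (2). \qed

\subsection{Proof of Theorem A}
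If $q\in\mathbf U(S)$, then $f_q$ must be the map of least area for $\rho_q$, so $q$ lies in the exceptional set of Theorem C. Hence
$$\PP_\sigma(\mathbf U(S))\leq\exp\big(-ce^{-2A/\sigma^2}g\big)\qquad\textrm{for }\sigma\leq\sigma_1.$$
For fixed $\sigma$, this is the upper bound in (3). Taking $\sigma_1=1$ and $\tau_1=4A$ gives (2), since then $e^{-2A/\sigma^2}\geq g^{-1/2}$.

For the remaining statements, cover $S$ by at most $Cg$ discs $B(y_i,\ell/8)$. By \eqref{mean} and Theorem B, there is a constant $s>0$ such that
$$\bigcap_i\{\|q\|_{y_i}\leq s\}\subset\mathbf U(S).$$
The sets on the left are closed, convex and symmetric. The correlation inequality and Lemma \ref{ball} give $\PP_\sigma(\mathbf U(S))\geq c(s,\sigma)^{Cg}$, which is the lower bound in (3).

Finally, each function $\|q\|_{y_i}$ is $1$-Lipschitz, with mean at most $C\sigma$. Once $C\sigma\leq s/2$, concentration and a union bound give
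$$1-\PP_\sigma(\mathbf U(S))\leq Cg\exp\big(-s^2/(4\sigma^2)\big).$$
Let $\tau_0=\min(s^2/12,A)$. If $\sigma^2\leq\tau_0/\log g$ and $g$ is large, then the right side is at most $Cg^{-2}\leq1/g$. This proves (1). \qed

\end{document}
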